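# Enclosed area distribution in percolation: the exact order up to the threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $N(A)$ be the density of two-dimensional percolation hulls that enclose an area at least $A$. Ziff (2005) proposed from simulations that, away from $p_c$, the critical law $N\propto 1/A$ is multiplied by a scaling function with tail $\exp(-A/A^*)$. We prove instead that
$$N(A)\asymp A^{-1}(1+A/A^*)^{1/4}\exp\big(-\sqrt{A/A^*}\big).$$
Here $A^*$ is given exactly by the Wulff construction and is of the order of the squared correlation length $\xi^2$. The implied constants are uniform in $A$ and stay bounded as $p\to p_c$. The result covers external and internal hulls, for bond percolation on the square lattice and site percolation on the triangular lattice. On the triangular lattice it gives the tail $x^{1/4}e^{-2\sqrt{\pi x}}$ for the scaling function in the variable $x=A/\xi^2$.

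## 1. Percolation hulls

Both models have $p_c=1/2$, and we treat both as independent colourings of the sites of a planar triangulation. In the bond model the sites are the vertices of $\mathbb Z^2$ (always open), the centres of the faces (always closed) and the midpoints of the bonds (open with probability $p$). Their cells are octagons and squares.

A *hull* is a closed curve separating open cells from closed cells. A finite cluster has one external hull, and one internal hull for each hole. We define
$$N^\pm(A)=\text{mean number, per unit area, of external }(+)\text{ or internal }(-)\text{ hulls enclosing area}\ge A .$$
Exchanging the colours exchanges $p$ with $1-p$ and $N^+$ with $N^-$. We therefore take $p_0\le p<1/2$, with $p_0>0$ fixed. Constants $c,C$, and those implicit in $\asymp$, do not depend on $p$ or $A$.

The connection probabilities define a norm $\tau(x)=-\lim_n n^{-1}\log\mathbb P(0\leftrightarrow nx)$. Let $\xi=1/\tau(1,0)$, and put
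$$W=\{t:\ t\cdot x\le\tau(x)\text{ for all }x\},\qquad A^*=\frac1{4|W|}\asymp\xi^2. \tag{1}$$

## 2. Earlier results on the area distribution

At the critical point, Cardy and Ziff (2003) derived $N\sim C_0/A$ with $C_0=1/(8\pi\sqrt3)$. Off the critical point, Ziff (2005) wrote
$$N(A)\sim \frac{C_0}{A}\,G(A/A^*) \tag{2}$$
and inferred from his data that $G$ decays exponentially.

For *fixed* $p$, Alexander, Chayes and Chayes (1990) showed that an open circuit enclosing area $A$ has probability $\exp(-(1+o(1))\sqrt{A/A^*})$. Alexander (2001) reduced the error in the exponent to $A^{1/6}$ times logarithms, and Hammond (2012) analysed the roughness of the circuit. Hryniv and Ioffe (2004) found sharp asymptotics for self-avoiding polygons in a quadrant. The power of $A$ found below corresponds to the droplet exponent $5/4$ predicted by Lubensky and McKane (1981).

Estimates at fixed $p$ do not determine $G$, because (2) concerns the limit $p\to p_c$ with $A/A^*$ held fixed. Near criticality, Cerf and Messikh (2010) obtained the leading exponential order for Ising droplets in a restricted joint limit. D'Alimonte and Manolescu (2025) obtained uniform Ornstein–Zernike estimates for the two-point function. We know of no earlier estimate for percolation droplets that identifies even the exponential rate uniformly in $p$.

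## 3. Uniform form of the area distribution

**Theorem.** *In both models, for all $p\in[p_0,1/2)$ and all $A\ge1$,*
$$N^\pm(A)\asymp\frac1A\Big(1+\frac A{A^*}\Big)^{1/4}\exp\Big(-\sqrt{A/A^*}\Big). \tag{3}$$

The proof cuts a long cluster into exactly independent pieces of size comparable to $\xi$ (Sections 5–7). It then estimates a quarter of a droplet (Sections 8 and 9) and assembles four quarters (Sections 10–12).

Several ideas are borrowed. Skeletons and renewal come from Campanino and Ioffe (2002), and renewal at scale $\xi$ from D'Alimonte and Manolescu (2025). Randomised renewal points appear in Ott and Velenik (2018), and a position-dependent tilt in Hryniv and Ioffe (2004). Our choice of tilt imitates Schmidt's (1939) proof of the isoperimetric inequality. The renewal statements that we need are proved here.

## 4. Units and standard estimates

We use the Harris and BK inequalities and two facts from near-critical theory (Kesten 1987; Nolin 2008).

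* A rectangle of given shape, and of size at most a given multiple of $\xi$, is crossed by an open path with probability bounded below. The same holds for a closed path (RSW).
* A box of side $\xi$ is connected to distance $n\xi$ with probability at most $Ce^{-cn}$.

**Small areas.** For $A\le C\xi^2$, (3) says that $N^\pm\asymp1/A$. With probability bounded below, three concentric annuli of size comparable to $\sqrt A$ contain a closed, an open and a closed circuit. This produces hulls of both kinds and gives the lower bound. Conversely, a hull of area at least $A$ crosses one of a family of annuli of size $c\sqrt A$ and density $C/A$. The number of hulls crossing an annulus is at most twice the number of disjoint open crossings, whose mean is bounded by RSW and BK. From now on $A/A^*$ is large.

**Coordinates.** Statement (3) is unchanged by a linear change of coordinates. We use coordinates $(s,v)$ whose basis vectors are lattice vectors of length comparable to $\xi$, long enough that cells have diameter below $1/100$.

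On the square lattice we take two perpendicular vectors of equal length, along the axes or along the diagonals, whichever have the larger $\tau$ per unit length. On the triangular lattice we take an integer multiple of the pair $(2,\pm\sqrt3)$.

The model is then invariant under translations by $\mathbb Z^2$ and under reflection in the lines $v=\pm s$. Let $|x|$ be the sup norm, $B(x,\rho)$ its ball, and $B(x)=B(x,1)$. We have $\tau(x)\asymp|x|$.

Put $\alpha=\tau(1,1)/2$ and $\beta=\tau(1,-1)/2$. Then
$$\tau(x)\ge1.1\max(\alpha,\beta)\,|x|. \tag{4}$$
On the square lattice this holds with $\sqrt2$ in place of $1.1$. On the triangular lattice, a norm with sixfold symmetry varies on a circle by a factor at most $2/\sqrt3$, which gives $3/\sqrt7>1.1$.

The part of $\partial W$ in the sector $t_1\ge|t_2|$ is an arc
$$T=\{(\psi(\theta),-\theta):-\alpha\le\theta\le\beta\}.$$
The function $\psi$ is concave and 1-Lipschitz, with $\psi(-\alpha)=\alpha$, $\psi(\beta)=\beta$ and $\psi(0)\ge1.1\max(\alpha,\beta)$. On $T$ we have $t_1\ge0$ and $|t_2|\le\max(\alpha,\beta)$. So (4) provides $\eta>0$ such that
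$$\tau(x)-t\cdot x\ge\eta|x|\qquad\text{for }t\in T,\ x_1\le\eta|x|. \tag{5}$$

**Three estimates.** Gluing translates of a connection by circuits around unit boxes (RSW and Harris), and using the definition of $\tau$, gives
$$\mathbb P(B(x)\leftrightarrow B(y))\le Ce^{-\tau(y-x)}. \tag{6}$$
A large block is connected to a distance equal to its side with small probability. Counting connected sets of blocks therefore gives
$$\mathbb P(\text{a cluster meeting }B(x)\text{ meets more than }n\text{ unit squares})\le Ce^{-cn}. \tag{7}$$
Finally, consider the clusters that meet $B(x)$, leave $B(x,2)$, and contain a witness of a given increasing event $E$. By BK and RSW, their mean number is at most $\sum_j\mathbb P(E)(1-c)^j=C\mathbb P(E)$. We use this to pass from probabilities to mean numbers.

**Skeletons.** Given a self-avoiding path from $B(x)$ to $B(y)$, cut it each time it has moved a distance $k$ from the previous cut, and round the cuts to $\mathbb Z^2$. This gives its *$k$-skeleton* $x=x_0,\dots,x_n=y$. By BK and (6), an open path with a given skeleton exists with probability at most $\prod_iCe^{-\tau(x_{i+1}-x_i)}$.

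## 5. Cutting a cluster into independent pieces

Let $K$ be a large integer, fixed in Lemma 1, and let $M=10K$. A *column* is a line $s=m$ with $m\in M\mathbb Z$. Its *core* is the strip $|s-m|<3$, and its two *wings* are the strips $3\le\pm(s-m)\le5K$. A column is a *gate* of a cluster $\mathcal C$ if the following three conditions hold.

* **(G1)** In each wing, exactly one component $\mathcal C^\pm$ of the part of $\mathcal C$ in that wing both touches the outer edge and meets $\{|s-m|\le4K\}$. The set $I^\pm$ of core sites adjacent to $\mathcal C^\pm$ is nonempty and lies in $B(x^\pm,K)$. Here $x^\pm$ is the point of the column whose ordinate is the integer part of the lowest ordinate in $I^\pm$.
* **(G2)** $|x^+-x^-|\le K$.
* **(G3)** The set $D$ of the remaining sites of $\mathcal C$ in $\{|s-m|\le4K\}$ lies in $B(x^-,3K)$. It contains a path from $I^-$ to $I^+$. For each sign it also contains a path inside $B(x^\pm,K)$ from $I^\pm$ to the line $s=m\pm1$.

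Call a site *free* if it is neither in $\mathcal C^\pm$ nor a neighbour of $\mathcal C^\pm$ in a wing. Then $D$ is the union of the open clusters of free sites that meet $I^-\cup I^+$.

Given $\mathcal C^\pm$, colour the free sites afresh. Let $f$ be the probability that the resulting $D$ satisfies (G3). Let $g^\pm$ be the probability that it contains the required path from $I^\pm$ to $s=m\pm1$. The number $g^-$ depends only on $\mathcal C^-$, and $g^+$ only on $\mathcal C^+$. We claim that
$$\kappa\,g^-g^+\le f\le g^-g^+ ,\qquad \kappa=\kappa(K)>0. \tag{8}$$

The upper bound holds because the two paths use disjoint regions. For the lower bound, add open vertical crossings of the two rectangles $1\le\pm(s-m)\le2$ in $B(x^-,2K)$, and an open horizontal crossing joining them. All of these use core sites, which are free. By RSW and Harris, this joins $I^-$ to $I^+$ with probability at least $c(K)g^-g^+$. Independently, with probability at least $c$, no open path of free sites crosses the annulus between radii $2K+2$ and $3K-1$. This proves (8).

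Given the cluster, **mark** each gate independently with probability $\kappa g^-g^+/f$. By (8) this probability lies in $[\kappa,1]$.

Suppose that $\mathcal C$ joins $B(x)$ to $B(y)$. We consider only columns with $x_1+M\le m\le y_1-M$. The cores of the $n$ marked gates divide the plane into two half-planes and $n-1$ strips. In each of these regions, a component of $\mathcal C$ must touch a core. It is therefore part of some $D$, or it contains some $\mathcal C^\pm$. Since $\mathcal C$ crosses each strip, there is exactly one component of the second kind. We call it a *piece*. By (G1), it coincides with $\mathcal C^\pm$ within distance $4K$ of the column.

The probability that $\mathcal C$ is a cluster is now a product. There is one factor for each piece being a cluster of its own region, and one for each $D$, since these lie in disjoint boxes. An unmarked gate depends only on the piece that contains it. Conversely, pieces satisfying (G1) and (G2), and sets $D$ satisfying (G3), always assemble into a cluster with these gates. Summing over $D$ at a marked gate gives $f\cdot\kappa g^-g^+/f=\kappa g^-g^+$, which splits between the two adjacent pieces.

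Accordingly, the *weight* of a piece is the probability that it is an unmarked cluster of its region, multiplied by the factors $g$ at its ends. Its *size* is $H=\lceil\text{diameter}\rceil+10K$. Let $F(Y,H)$ be the total weight of strip pieces of size $H$ that run from $x^+=0$ to $x^-=Y$. Define $F_{\rm in}$ and $F_{\rm out}$ in the same way for the half-plane pieces.

Put $z_0=x$ and $z_{n+1}=y$, and let $z_i=(s_i,v_i)$ be the point $x^-$ of the $i$th marked gate. The *steps* are
$$X_i=z_{i+1}-z_i=Y_i+(0,\zeta_i).$$
Here $\zeta_0=0$, and for $i\geq1$ the *jump* $\zeta_i$ is the ordinate of $x^+-x^-$. The mean number of marked clusters with given data is exactly
$$F_{\rm in}(Y_0,H_0)\ \prod_{i=1}^{n-1}\kappa F(Y_i,H_i)\ \cdot\ \kappa F_{\rm out}(Y_n,H_n), \tag{9}$$
whatever the integers $\zeta_1,\dots,\zeta_n\in[-K,K]$. The factorisation holds piece by piece, so restrictions on individual pieces may be included. The $i$th piece and the adjacent sets $D$ lie in $B(z_i,H_i)$.

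## 6. Unmarked pieces are short

**Lemma 1.** *One can choose $K$ and constants $K',\delta_0,c_0>0$ with the following property. Let $\Sigma$ be the plane, a vertical half-plane or a vertical strip. Let $O\subset\mathbb R^2$, and let $U$ be a locally Lipschitz function whose gradient is within $\delta_0$ of $T$ on the $K'$-neighbourhood of $O$. For $H\ge10$, consider the unmarked clusters of $\Sigma$ that have diameter at least $H$ and contain a path in $O$ from $B(x)$ to $B(y)$. Their mean number is at most*
$$C\exp\big(U(x)-U(y)-c_0H\big).$$

*Proof.* Choose such a path $\gamma$, self-avoiding, with $k$-skeleton $x_0,\dots,x_n$. Until $k$ is fixed, constants do not depend on it.

Assign each component of $\mathcal C\setminus\gamma$ to one adjacent section of $\gamma$. A section, together with the components assigned to it, is a *bead*. Let $\rho_i$ be the integer part of $1/k$ times the largest diameter of a component assigned to section $i$. The $i$th bead is connected and lies in $B(x_i,(\rho_i+3)k)$.

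Call a step $\Delta$ of the skeleton, other than the last, *bad* if $\Delta_1\le\eta|\Delta|$. Let $\nu$ be the number of bad steps plus $\sum\rho_i$. The cluster has diameter at most $Ck(n+\nu)$.

On every step, $\tau(\Delta)$ minus the increment of $U$ is at least $-C\delta_0k$. On a bad step, (5) improves this by $\eta k/2$. A component with $\rho_i\ge1$ costs a further factor $Ck^2e^{-ck\rho_i}$, by BK. There are at most $(Ck^2)^n2^{n+\nu}$ choices of data. So for large $k$, the clusters with given $n$ and $\nu$ have mean number at most
$$e^{U(x)-U(y)}\big(Ck^4e^{C\delta_0k}\big)^ne^{-ck\nu}. \tag{10}$$

*Finding gates.* Call a column *spoiled* if the slab $|s-m|\le6K$ meets $B(x_i,(\rho_i+3)k)$ for some $i$ such that step $i$ is bad or last, or $\rho_i\ge1$. We claim that an unspoiled column is a gate, provided $K/k$ is a large enough constant depending only on $\eta$.

Near such a column, every step advances by at least $\eta k/2$ and every bead has radius at most $3k$. The skeleton therefore passes through the wings once, from left to right. In each wing, the beads centred more than $3k$ from both edges form a connected chain. Following $\gamma$ in both directions shows that the component containing this chain touches both edges. This component is $\mathcal C^\pm$.

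Every other site of $\mathcal C$ with $|s-m|\le4K$ belongs to a bead centred within $3k+4$ of the column. These beads have total diameter at most $Ck/\eta\le K/2$, and $I^\pm$ lies next to them. This gives (G1), (G2) and the inclusion in (G3). The part of $\gamma$ that passes from $\mathcal C^-$ to $\mathcal C^+$ supplies the paths in (G3).

At most $C(\nu+1)$ columns are spoiled, while $y_1-x_1\ge\eta kn/2-Ck(\nu+1)$. Hence there is $\varepsilon>0$, independent of $k$, such that a cluster with $\nu<\varepsilon n$ has at least $\varepsilon n-C$ gates.

*The case $\nu\ge\varepsilon n$.* Fix $k$ so large, and $\delta_0$ so small, that (10) is at most $e^{U(x)-U(y)-ck\nu/2}$ in this case. This fixes $K$ and $\kappa$. Summing over $n$ and $\nu$ gives the required bound.

*The case $\nu<\varepsilon n$.* The cluster is unmarked with probability at most $Ce^{-\kappa\varepsilon n}$. To count these clusters we use a second scale $k'\gg k$. The $k'$-skeleton of $\gamma$ has at most $Ckn/k'+1$ steps, so their mean number is at most
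$$C(k')\exp\Big(U(x)-U(y)+Ckn\Big(\frac{\log k'}{k'}+\delta_0\Big)\Big).$$
Take $k'$ large and decrease $\delta_0$, so that the last term in the exponent is below $\kappa\varepsilon n/2$. Put $K'=2k'+10K$. Summing over $n\ge cH/k$ completes the proof. ∎

## 7. The effective random walk

Apply Lemma 1 with $U(x)=t\cdot x$, $t\in T$. It gives
$$\sum_{Y,H}F(Y,H)\,e^{t\cdot Y+cH}\le C, \tag{11}$$
and the same bound for $F_{\rm in}$, $F_{\rm out}$ and the clusters with no mark. Let
$$\hat F(t)=\kappa\sum_{\zeta,Y,H}F(Y,H)e^{t\cdot Y+t_2\zeta}.$$
Then
$$\hat F(t)=1\qquad(t\in T). \tag{12}$$

To see this, consider $\sum_y\mathbb P(B(0)\leftrightarrow B(y))e^{\lambda t\cdot y}$. By (6) and the definition of $W$, it converges for $0<\lambda<1$ and diverges for $\lambda>1$. For $\lambda$ near 1, (9) and (11) show that it converges exactly when $\sum_n\hat F(\lambda t)^n$ does. Continuity gives (12).

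Thus $\kappa F(Y,H)e^{t\cdot X}$ is a probability law $\mathbf P_t$ on steps, and $H$ has a uniform exponential tail under it. The jump $\zeta$ is independent of $(Y,H)$, with law proportional to $e^{t_2\zeta}$ on $[-K,K]$. The implicit function theorem applied to (12) gives $|\psi''|\le C$. It also shows that the mean step at $t=(\psi(\theta),-\theta)$ has slope $\psi'(\theta)$.

The jumps supply the following local estimate.

**Lemma 2.** *Let $\zeta_i$ be independent jumps as above, with possibly different tilts, and let $\lambda_i\in[0,C]$. Suppose there are two groups of at least $n'$ indices each, such that values of $\lambda_i$ from different groups differ by at least $c$. Put $S=\sum\zeta_i$ and $S'=\sum\lambda_i\zeta_i$.*

*(a) $\mathbf P(S=j,\ |S'-u|\le1)\le C/n'$ for all $j$ and $u$.*

*(b) There is a constant $b$ with the following property. Suppose that $n'$ and the total number of indices are both comparable to a large number $R$. If $(j,u)\in\mathbb Z\times\mathbb R$ is within $L\sqrt R$ of the mean of $(S,S')$, then $\mathbf P(S=j,\ |S'-u|\le b)\ge c(L)/R$.*

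*Proof.* Each jump takes the values 0 and 1 with probability at least $c$. So, for $|\omega|\le\pi$ and $|\omega'|$ at most a small constant $\omega_0$,
$$|\mathbf Ee^{i(\omega S+\omega'S')}|\le\exp\Big(-c\sum_i\operatorname{dist}(\omega+\omega'\lambda_i,2\pi\mathbb Z)^2\Big)\le e^{-cn'(\omega^2+\omega'^2)}.$$
The indicator of an interval has an integrable majorant whose Fourier transform is supported in $[-\omega_0,\omega_0]$. If the interval is long enough, it also has such a minorant with positive integral (Vaaler 1985).

Fourier inversion with the majorant gives (a). For (b), invert with the minorant and rescale $(\omega,\omega')$ by $\sqrt R$. The covariance matrix of $(S,S')/\sqrt R$ is bounded and uniformly nondegenerate. The central limit theorem and dominated convergence give the claim. ∎

## 8. Area of a quarter droplet

Define $R$, $a$ and $\Phi$ by
$$A=R^2|W|,\qquad a=A/4,\qquad \Phi=\sqrt{A/A^*}=8a/R\asymp R .$$
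The Wulff droplet of area $A$ is $RW$ turned through a right angle. In the quadrant $Q=\{v\ge|s|\}$, its boundary is the graph of $\Psi(s)=R\psi(s/R)$ for $-\alpha R\le s\le\beta R$. We extend $\Psi$ by constants outside this interval.

Let $\delta$ be small, and let $\ell,r$ be integers within $\delta R$ of $\alpha R,\beta R$. Put $P=(-\ell,\ell)$ and $P'=(r,r)$. For $-\ell\le s\le r$ define
$$h=\frac{\alpha+\beta}{\ell+r},\qquad\theta(s)=-\alpha+h(s+\ell),\qquad t(s)=\big(\psi(\theta(s)),-\theta(s)\big)\in T .$$
Extend $t$ by constants as well.

Consider a graph $v(s)$ from $P$ to $P'$, with vertical segments allowed. Integrate by parts and use $\int_{-\alpha}^\beta(\psi-|\theta|)\,d\theta=a/R^2$. This gives
$$\int t\cdot dz=J+h\Big(\int_{-\ell}^r(v-|s|)\,ds-a\Big), \tag{13}$$
where
$$J=a\Big(h+\frac1{hR^2}\Big)+\frac{(h\ell-\alpha)^2}{h}.$$
Since $h\ell-\alpha=\beta-hr$, and $a(h+1/(hR^2))=2a/R+a(hR-1)^2/(hR^2)$, we obtain
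$$J-\frac\Phi4\asymp\frac{(\ell-\alpha R)^2+(r-\beta R)^2}{R}. \tag{14}$$

For a sequence of steps from $P$ to $P'$, put
$$\hat a=\sum_i\int_{s_i}^{s_{i+1}}(v_i-|s|)\,ds,\qquad V=\sum_iH_i^2 .$$
Apply (13) to the staircase through the points $z_i$. Since $t(s)$ is $C/R$-Lipschitz,
$$\sum_it(s_i)\cdot X_i=J+h(\hat a-a)+O(V/R). \tag{15}$$

By Cauchy–Schwarz, if all $H_i\le C\sqrt R$, then an interval of length $cR$ contains at least $c'R^2/V$ of the $s_i$. Also, $\hat a/R$ is an affine function of the jumps, with coefficients $\lambda_i=(r-s_{i+1})/R$. Lemma 2 therefore applies to the final height and the area, with $n'\asymp R^2/V$.

## 9. Upper bound in one quadrant

The *area below* a path in $Q$ is the area of the set of points of $Q$ that lie vertically below some point of the path. Let $O=\{|v-\Psi(s)|\le\delta R\}$.

**Lemma 3.** *If $\delta$ is small enough, the probability of an open path in $Q\cap O$ from $B(P)$ to $B(P')$, with area at least $a$ below it, is at most $CR^{-1}e^{-J}$.*

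*Proof.* We bound the mean number of clusters containing such a path, using (9). Call a step *long* if $H_i>\sqrt R$. A cluster without marks counts as a single long step.

*Sequences with a long step.* Define
$$U(s,v)=\int_{-\ell}^s(t_1+t_2\Psi')\,ds'+t_2(s)(v-\Psi(s)).$$
For $-\ell<s<r$ we have $t\cdot dz=dU+h(v-\Psi)\,ds$, and elsewhere $t\cdot dz=dU$. Thus $\nabla U$ is within $C\delta$ of $T$ near $O$, and Lemma 1 applies.

On $[s_i,s_{i+1}]$, the function $e(s)=\min(v_i+3H_i,\Psi(s)+\delta R)$ lies above both the path and $|s|$. The area below the path outside $[-\ell,r]$ comes from the two end pieces. Each contributes at most $CH_i\min(H_i,\delta R)$. Put
$$\phi_i=U(z_{i+1})-U(z_i)+h\int_{s_i}^{s_{i+1}}(e-\Psi)\,ds,$$
adding $h$ times this extra area for the two end pieces.

The area condition and (13) give $\sum\phi_i\ge J$. The two terms in the definition of $e$ give, respectively,
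$$\phi_i\le t(s_i)\cdot X_i+CH_i^2/R,\qquad\phi_i\le U(z_{i+1})-U(z_i)+C\delta H_i .$$

Multiply the weight of each step by $e^{\phi_i}$. By the first inequality, (11) and (12), the short steps from any point have total weight at most $1+C/R$. For the end pieces the bound is $C$.

Each piece contains a path in $O$ whose ends are within $2K$ of $z_i$ and $z_{i+1}$. So the second inequality and Lemma 1 bound the total weight of the long steps by $Ce^{-c\sqrt R}$, once $C\delta<c_0/2$. There are at most $CR$ steps. Hence the sequences with a long step contribute at most $CR^2e^{-J-c\sqrt R}$.

*Sequences of short steps.* The bound by $e$ gives $\hat a\ge a-CV$. By (15), the weight of a sequence is at most
$$e^{-J}\,e^{-h(\hat a-a)+CV/R}$$
times the product of its weights tilted by $e^{t(s_i)\cdot X_i}$.

Fix all $Y_i$ and $H_i$, and average over the jumps. By Lemma 2(a), the probability of ending at $P'$ with $\hat a$ in a given interval of length $R$ is at most $CV/R^2$. Summing over the intervals above $a-CV$ bounds this average by $Ce^{-J}R^{-1}e^{C'V/R}$.

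It remains to sum $e^{C'V/R}$ against the tilted weights. Each short step contributes at most $1+C/R$. The walk visits each column at most once, and the end pieces are summable by (11). The sum is therefore bounded. ∎

## 10. Upper bound for circuits

We first need the leading order, uniformly in $p$. Two closed curves are *$\rho$-close* if they have parametrisations that stay within distance $\rho$ of each other.

**Lemma 4.** *Consider open circuits that meet a given unit box and enclose area at least $A$. One site of the circuit may be closed. As $R\to\infty$, uniformly in $p$, such a circuit exists with probability at most $e^{-(1-o(1))\Phi}$. For each $\delta>0$, one that is not $\delta R$-close to a translate of the boundary of the Wulff droplet exists with probability at most $e^{-\Phi-c(\delta)R}$.*

*Proof.* Fix $\varepsilon>0$ and take $k$ large. Summing over skeletons shows that a circuit whose $k$-skeleton has $\tau$-length at least $\lambda$ exists with probability at most $C(\varepsilon)e^{-(1-\varepsilon)\lambda}$. It is therefore enough to prove two statements. The skeleton has length at least $(1-o(1))\Phi$, and length at most $(1+o(1))\Phi$ forces $o(R)$-closeness.

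Take a sequence of circuits with $k/R\to0$ and skeleton lengths $O(R)$, and rescale by $1/R$. Along a subsequence, the norms $\tau$ converge and the circuits converge uniformly to a rectifiable closed curve. Its $\tau$-length is at most the lower limit of the rescaled skeleton lengths. The points around which it winds form a set $E$ of area at least $|W|$, whose boundary lies on the curve.

Wulff's theorem states that the $\tau$-perimeter of $E$ is at least $2\sqrt{|W||E|}$, with equality only for translates and dilates of the Wulff droplet (Fonseca and Müller 1991). So the curve has length at least $2|W|=\Phi/R$. If equality holds, it runs exactly once around a translate of the droplet. ∎

Let $u(A)$ be the supremum over $z$ of the probability that an open circuit of area at least $A$ surrounds $z$. We show that
$$u(A)\le CR^{1/2}e^{-\Phi}. \tag{16}$$
By (7) and Lemma 4, we may assume that the circuit lies within $CR$ of $z$ and is $\delta_1R$-close to a Wulff boundary, where $\delta_1\ll\delta$.

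Bisect the enclosed region by a line parallel to $v=s$. Bisect each half by a half-line parallel to $v=-s$. Round the two apexes $o,o'$ to lattice points on a common line of the first direction. This gives four quadrants, each the image of $Q$ under a symmetry of the model. Each contains area at least $a-CR$ of the region.

The dividing lines lie within $C\delta_1R$ of the axes of the droplet. So the circuit consists of four *main arcs*, one inside each quadrant, alternating with four *junction arcs*. A junction arc runs from the first to the last visit to one of the four dividing rays. Let $d\le C\delta_1R$ be the largest junction diameter, rounded up to a positive integer.

Every enclosed point of a quadrant lies below its main arc or below an adjacent junction arc. The area below each main arc is thus at least $a'=a-CR-Cd^2$. Lemma 3 applies with $a'$ in place of $a$. This change costs a factor at most $Ce^{C\delta_1d}$. The largest junction arc is disjoint from the main arcs, apart from end sites, and by BK it contributes a factor $Ce^{-cd}$.

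Let $(\ell_j,r_j)$ be the end parameters of the four main arcs. Up to errors $O(d)$ they satisfy
$$\ell_1=\ell_2,\qquad\ell_3=\ell_4,\qquad r_1+r_2=r_3+r_4,$$
and they determine $o'-o$. Five parameters are free, and by (14) the sum over each contributes $C\sqrt R$. There are $CR^2$ choices of $o$. Hence
$$u(A)\le CR^2\cdot R^{5/2}\cdot R^{-4}e^{-\Phi}\sum_dd^4e^{-cd+C\delta_1d}+e^{-\Phi-cR}.$$
For small $\delta_1$ this is (16).

## 11. Proof of (3): the upper bound

Averaging over $z$ shows that $AN^\pm(A)$ is at most the supremum over $z$ of the mean number of such hulls around $z$. Hulls of one kind around $z$ belong to different clusters. Each of these clusters has an external hull around $z$ of area at least $A$. By BK it is enough to show that such a cluster exists with probability at most $CR^{1/2}e^{-\Phi}$.

This does not follow at once from (16), since an external hull also encloses the branches of the cluster. By (7) we may assume that the cluster meets at most $C_1R$ unit squares.

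**One circuit carries almost all the area.** Remove the unit squares that the cluster meets. The bounded components of the rest have total perimeter at most $4C_1R$. Those of area below $\varepsilon A$ therefore have total area at most $C\sqrt\varepsilon A$. Any other component inside the hull is surrounded by a circuit of the cluster.

Take the circuits of the cluster whose interiors are maximal for inclusion. Let $A_1\ge A_2\ge\cdots$ be their areas, keeping only those at least $\varepsilon A$. There are at most $C/\varepsilon$ of them, and $\sum A_j\ge(1-C\sqrt\varepsilon)A$.

These circuits lie in different 2-connected blocks of the cluster. Root the tree of blocks, and delete from each circuit the cut site that leads towards the root, if it contains that site. The circuits are then disjoint. By BK and Lemma 4, given areas $A_j$ have probability at most
$$R^{C/\varepsilon}\exp\Big(-(1-\varepsilon)\sum_j\sqrt{A_j/A^*}\Big).$$
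Now $\sum\sqrt{A_j}\ge\sum A_j/\sqrt{A_1}$. So for any fixed $\delta_2>0$, taking $\varepsilon$ small shows that the event $A_1\le(1-\delta_2)A$ has probability at most $e^{-\Phi-cR}$.

Otherwise, a circuit of area at least $(1-\delta_2)A$ lies within $CR$ of $z$. Averaging over the points that it surrounds, we may assume, at the cost of a constant factor, that it surrounds a prescribed point $z'$.

**The branches.** Let $\gamma$ be the open circuit of largest area around $z'$. By (16) we may assume that its area is less than $A$. It then belongs to our cluster. Given $\gamma$, the other sites are conditioned only on a decreasing event. By Harris they are dominated by independent percolation.

By maximality, each component of the cluster outside $\gamma$ is attached to a single site of $\gamma$. For each unit square $x$ met by $\gamma$, let $\rho_x$ be the integer part of the largest diameter of such a component attached in $x$. The area of the hull exceeds that of $\gamma$ by at most $CR+C\sum_x\rho_x^2$.

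By BK, for any set $\mathcal X$ of these squares,
$$\mathbb P(\rho_x\ge k_x\text{ for all }x\in\mathcal X\mid\gamma)\le\prod_{x\in\mathcal X}Ce^{-ck_x}.$$
Fix $\lambda$, and choose $\delta_3$ with $\lambda\delta_3<c/2$. Expanding the product over $x$ gives
$$\mathbb E\Big[e^{\lambda\sum\rho_x^2/R};\ \max\rho_x\le\delta_3R\ \Big|\ \gamma\Big]\le(1+C/R)^{C_1R}\le C .$$

The square root $\sqrt{A/A^*}$ falls by at most $C_2j$ when $A$ falls by $jR$. With $\lambda$ large enough, the remaining probability is therefore at most
$$C\sum_{0\le j\le\delta_2A/R}u\big(A-(j+1)R\big)e^{-2C_2j}+u\big((1-\delta_2)A\big)\,CRe^{-c\delta_3R}.$$
Choose $\delta_2\ll\delta_3$ and apply (16). The total is at most $CR^{1/2}e^{-\Phi}$, which proves the upper bound in (3).

## 12. Proof of (3): the lower bound

**Good chains in one quadrant.** Take $\ell,r\in M\mathbb Z$ within $\sqrt R$ of $\alpha R,\beta R$. By (14), $J\le\Phi/4+C$. Run the walk from $z_0=P$, drawing step $i$ from $\mathbf P_{t(s_i)}$. Stop at the first $n$ with $s_n\ge r$.

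By Section 7,
$$\mathcal M_i=\sum_{j<i}\big(X_{j,2}-\psi'(\theta(s_j))X_{j,1}\big)$$
is a martingale whose increments have uniform exponential moments. For $i<n$,
$$v_i=\ell+\frac{\psi(\theta(s_i))-\alpha}{h}+\mathcal M_i+O(V/R). \tag{17}$$
The first two terms add up to $\Psi(s_i)+O(\sqrt R)$.

Call an index *middle* if $|s_i|\le\min(\alpha,\beta)R/2$, and *left* or *right* otherwise. Let $\mathcal F$ be generated by all the step variables except the middle jumps. Put $d_i=\min(s_i+\ell,r-s_i)$. If the constant $\Lambda$ is large, the following $\mathcal F$-measurable conditions hold together with probability at least $1/2$.

1. $V\le\Lambda R$, and $H_i\le\Lambda+d_i/100$ for every $i<n$.
2. $|\mathcal M_i|\le\Lambda+(s_i+\ell)/100$ for left indices, and $|\mathcal M_n-\mathcal M_i|\le\Lambda+(r-s_i)/100$ for right indices.
3. The conditional means of $v_n$ and $\hat a/R$ given $\mathcal F$ are within $\Lambda\sqrt R$ of $r$ and $a/R$. Here $\hat a$ is integrated up to $s=r$.

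Condition 1 follows from $\mathbf EV\le CR$ and a union bound over columns. Condition 2 follows from the exponential martingale inequality, applied from the start and from each column. Condition 3 follows from (17) and $\mathbf E\max_i\mathcal M_i^2\le CR$.

Now apply Lemma 2(b) to the middle jumps. With probability at least $c/R$, conditions 1–3 hold together with
$$v_n=r,\qquad a\le\hat a\le a+2bR.$$
We may also require $\max|\mathcal M_i|\le\varepsilon R$ for a small fixed $\varepsilon$, since this fails with probability at most $Ce^{-cR}$. Call such a sequence a *good chain*.

Condition 1 gives $s_n\le r+\Lambda$, so (15) holds up to a bounded error. The total untilted weight of good chains is therefore at least
$$cR^{-1}e^{-\Phi/4}. \tag{18}$$

We have $\psi\ge\alpha$ on $[-\alpha,0]$ and $\psi\ge\beta$ on $[0,\beta]$. Use (17) for left indices, and its analogue counted back from $z_n$ for right indices. This gives $v_i-|s_i|\ge0.9d_i-C$. For middle indices, $v_i-|s_i|\ge cR$.

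Translate every good chain upwards by a large integer constant. Then $v_i-|s_i|\ge10H_i$ for all $i<n$. Moreover, the region
$$\Omega=\bigcup_i\{s_i\le s<s_{i+1},\ |s|\le v\le v_i-2H_i\}$$
has area at least $a+R$.

By the factorisation of Section 5, (18) is a lower bound for
$$\sum_{\mathcal C'}\mathbb P(\mathcal C'\text{ is a cluster of its strip})\,g^+(\mathcal C')\,g^-(\mathcal C').$$
The sum is over clusters $\mathcal C'$ of the strips $-\ell+3\le s\le s_n-3$ that can be marked so as to give a translated good chain. Each of them lies in $Q$, at distance at least $10K$ from its boundary, and above $\Omega$.

**Closing the droplet.** Take four quadrants arranged as in Section 10. Choose parameters in the above range with $\ell_1=\ell_2$, $\ell_3=\ell_4$ and $r_1+r_2=r_3+r_4$. For each apex $o\in\mathbb Z^2$ there are at least $cR^{5/2}$ choices, and each choice determines $o'$.

Place one cluster $\mathcal C'$ in each quadrant. The four events concern disjoint sets of sites, so they are independent.

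At each junction, two ends lie within a bounded distance of each other. The paths counted by $g^\pm$ lead from each end out of its strip. From there a corridor of free sites runs horizontally to the dividing ray, and then along that ray. As in the proof of (8), the two ends are joined with probability at least $c$ times their two factors $g$. We can also require that everything attached to them stays in a box of bounded radius around the junction.

By (18), each choice of parameters thus produces a mean number of clusters at least $cR^{-4}e^{-\Phi}$.

Such a cluster contains a closed path that winds around $o$. Remove from each of the four regions $\Omega$ a vertical strip of bounded width at both ends. The remaining regions avoid the cluster, are connected to one another through the dividing rays, and have total area at least $A$. So the cluster has an internal hull, and hence also an external hull, of area at least $A$.

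**Each cluster is counted a bounded number of times.** In each quadrant, the region inside the external hull has area between $a$ and $a+CR$. It also contains a disc of radius $cR$ about each apex. Moving a dividing line by a distance $j$ therefore transfers an area at least $cR\min(j,cR)$. Hence the cluster determines the first line, and then the two half-lines, up to a bounded number of choices.

The cluster meets each dividing ray only in the junction box. This determines the $\ell_j$, the $r_j$ and the four strips, again up to a bounded number of choices. These in turn determine the four clusters $\mathcal C'$.

Summing over the parameters gives
$$N^\pm(A)\ge cR^{5/2}R^{-4}e^{-\Phi}=cR^{-3/2}e^{-\Phi}.$$
Since $A\asymp R^2$ and $A^*\asymp1$ in our units, this completes the proof of (3). ∎

## 13. Asymptotic behavior of $G(x)$

Return to lattice units, and define $G_p^\pm(x)=AN^\pm(A)/C_0$ at $A=xA^*$. By (3), every limit $G^\pm$ of these functions as $p\to p_c$ satisfies
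$$G^\pm(x)\asymp(1+x)^{1/4}e^{-\sqrt x}\qquad(x>0).$$
This excludes the exponential tail proposed by Ziff (2005), in the model that he simulated. It also excludes the alternative $\exp(-x^{2/D})$, $D=91/48$, considered there.

On the triangular lattice, Duminil-Copin (2013) proved that $\xi\tau$ converges to the Euclidean norm as $p\to p_c$. Then (1) gives $A^*\sim\xi^2/4\pi$. Hence, for $A=x\xi^2$ with $x\ge1$,
$$c\,x^{1/4}e^{-2\sqrt{\pi x}}\le\liminf_{p\to p_c}AN^\pm(A)\le\limsup_{p\to p_c}AN^\pm(A)\le C\,x^{1/4}e^{-2\sqrt{\pi x}} .$$

## 14. Average area and higher moments

Let $m_j^\pm=j\int_0^\infty A^{j-1}N^\pm(A)\,dA$. Then $m_2^\pm$ is the average area $\langle A\rangle$ of Ziff (2005). Integrating (3) gives, uniformly in $p$ and $j\ge2$,
$$m_j^\pm\asymp\Gamma\big(2j-\tfrac12\big)\,(A^*)^{j-1}.$$
This has three consequences.

* $\langle A\rangle\asymp A^*$, so Ziff's area scale is comparable to (1). On the triangular lattice, $\xi=|p-p_c|^{-4/3+o(1)}$ (Smirnov and Werner 2001), which gives the exponent $8/3$ that he measured on the square lattice.
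* The ratio of external to internal moments stays bounded above and below, uniformly in their order.
* $m_{j+1}/m_j\asymp j^2A^*$. An exponential tail would give $jA^*$.

## 15. Conclusions

Formula (3) describes the enclosed area distribution, up to constant factors, from the lattice scale through the critical window to arbitrarily large droplets. The off-critical factor is a stretched exponential, with the exact Wulff rate and prefactor exponent $1/4$. Both are the same for external and internal hulls.

## 16. Note

We have not determined the constant multiplying $x^{1/4}$ or the value of the amplitude ratio. Nor have we proved that $G_p^\pm$ converges; the bounds hold for every limit point. Near-critical scaling limits on the triangular lattice are constructed by Garban, Pete and Schramm (2018) and Yao (2026), and the proof of (3) does not use them.
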